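# Mean free path and spatial extent of elastic waves in heterogeneous media at arbitrary disorder strength

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study low-frequency elastic waves in solids of dimension $d\ge2$ whose Lamé coefficients are bounded functions of a Gaussian field. The correlations are either short ranged ($\rho=0$) or decay as $|x|^{2\rho-d}$, and the contrast is arbitrary. We prove that a wave of frequency $\omega$ follows a deterministic dispersion relation over a distance $\ell$, up to logarithmic factors. Here $\ell=\omega^{-(d+1-2\rho)}$ for $\rho\le(d-1)/2$, and $\ell=\omega^{-2/(2+2\rho-d)}$ for $(d-1)/2<\rho<d/2$. With high probability, no mode of that frequency is localized on a shorter scale. When the moduli increase with the field, a matching lower bound on the scattered intensity shows that the exponents of the mean free path are exact. For short-range disorder they are Rayleigh's, $\omega^{-3}$ in two dimensions and $\omega^{-4}$ in three, whereas long-time homogenization theory reaches $\omega^{-2}$ in both.

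## I. INTRODUCTION

Sound in a disordered solid, like an electron in a random potential, can be localized by multiple scattering [1]. Long waves, however, average over the heterogeneities. For weak, short-range disorder the Born approximation gives Rayleigh's mean free path $\ell\sim\omega^{-(d+1)}$. Field-theoretic calculations indicate that power-law correlations modify this law [2].

Sepehrinia, Bahraminasab, Sahimi and Rahimi Tabar [3] analyzed two-dimensional (2D) elastic media with such correlations by a one-loop renormalization group (RG) calculation at long wavelengths. For $\rho<1$ they found a stable Gaussian fixed point with a small basin of attraction, and interpreted the runaway flow outside it as localization. They left open the effect of higher loops and the extension to 3D.

At arbitrary contrast, rigorous information comes from homogenization theory. The strongest results known to us are those of Duerinckx, Gloria and Ruf [4], who extended the work of Benoit and Gloria [5]. For short-range disorder in 2D and 3D they describe the wave over distances up to about $\omega^{-2}$. They note that the two-scale expansion cannot in general be continued further, although ballistic transport might last longer. Duerinckx and Gloria [6] derived lower bounds on localization lengths from these expansions.

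For Schrödinger operators with a *weak* potential, the scale of the mean free path was reached by Schlag, Shubin and Wolff and by Chen [7]. Black, Drogin and Hernández [8] gave a short proof using the noncommutative Khintchine inequality. We borrow that idea, together with Bourgain's way of weighting the Born series [9]. Those arguments require a small perturbation that is linear in the random variables. Our disorder is neither small nor linear, and it multiplies the highest derivatives.

The purpose of this paper is to reach the mean free path at arbitrary contrast. We eliminate the short wavelengths exactly, using an infrared regulator of the kind employed in the functional RG [10]. We then bound the remaining disorder in operator norm near the frequency shell. The exponents agree with what weak-scattering theory suggests. What is new is their proof without a small coupling.

Section II defines the model, and Sec. III constructs the regulated Green function. Section IV derives the results, which are compared with earlier work in Sec. V and summarized in Sec. VI. A local elliptic estimate is proved in the Appendix.

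## II. THE MODEL AND THE SCALED WAVE EQUATION

At unit mass density, the displacement obeys
$$
\partial_t^2u=\nabla\cdot\mathsf C(\eta(x))\nabla u,\qquad 
\mathsf C(\eta)X=\lambda(\eta)(\operatorname{tr}X)\mathbb 1+\mu(\eta)(X+X^T).
$$
The functions $\lambda\ge0$ and $\mu\ge a>0$ are bounded and $C^1$, with bounded derivatives. The field $\eta$ is real, centered, stationary and Gaussian, with spectral density
$$
S(q)=\big(D_0+D_\rho|q|^{-2\rho}\big)e^{-|q|^2},\qquad D_0\ge0,\quad D_\rho>0,\quad 0\le\rho<d/2. \tag{1}
$$
This is the correlator of Ref. [3] with a smooth cutoff at unit length. We put $\gamma=d-2\rho\in(0,d]$, so that the covariance is $O(|x|^{-\gamma})$. No parameter of the medium is assumed small.

We measure lengths and times in units of $1/\omega$. The equation becomes $\partial_t^2u=-Hu$, where
$$
H=-\nabla\cdot\mathsf C(\eta_\omega)\nabla,\qquad \eta_\omega(x)=\eta(x/\omega).
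$$
The field $\eta_\omega$ has spectral density $S_\omega(q)=\omega^dS(\omega q)$. Korn's identity gives $H\ge-a\Delta$. A spectral value $E$ of $H$ corresponds to the physical frequency $\omega\sqrt E$.

Fix $\vartheta\in C_c^\infty(1,2)$ equal to 1 on $[5/4,7/4]$. Waves in this band are propagated by
$$
U(t)=g(H),\qquad g(E)=\vartheta(E)e^{-it\sqrt E}.
$$
For deterministic $u\in L^2$, the scattered (incoherent) intensity is
$$
I(t)=\mathbb E\,\|U(t)u-\mathbb EU(t)u\|^2 .
$$
The results involve the quantities
$$
\delta(t)^2=\omega^\gamma\big(t+t^{2-\gamma}\big),\qquad
\tau=\begin{cases}\omega^{-\gamma},&\gamma\ge1,\\ \omega^{-\gamma/(2-\gamma)},&\gamma<1,\end{cases}\qquad
\epsilon=\omega^{\min(\gamma,2)/2}. \tag{2}
$$
For $1\le t\le\tau$ we have $\delta(t)^2\le2t/\tau$. In the original units, $\tau$ corresponds to the length $\ell=\tau/\omega$.

Throughout, $A\ge4d+2$ is an arbitrary fixed number, $\chi(x)=(1+\omega^A|x|)^{-1}$, and $\omega$ is sufficiently small. We write $X\lesssim Y$ for $X\le CY$, and $X\prec Y$ for $X\le|\ln\omega|^CY$. The constants, and the threshold for $\omega$, depend only on the medium, $\vartheta$ and $A$. A bar over an operator denotes its expectation.

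Besides textbook operator theory, we use three known results.

**(F1) Homogenization** [11,12]. Almost surely, as $\omega\to0$, $H$ converges in the strong resolvent sense to a constant-coefficient elliptic operator. By isotropy, its symbol is $\sum_\alpha c_\alpha^2|k|^2\Pi_\alpha(k)$. Here $c_\alpha>0$, and $\Pi_\alpha$, $\alpha\in\{\parallel,\perp\}$, are the longitudinal and transverse projections.

**(F2) Large-scale regularity** (Ref. [12], in the form given in Secs. 2.1 and 2.3 of Ref. [13], which covers elasticity). There is a stationary Lipschitz field $r_*\ge1$ with $\mathbb E\exp(r_*^c/C)\le2$ for some $c>0$, with the following property. If $Hu=0$ in $B_s(x)$, then
$$
[\nabla u]_r\lesssim[\nabla u]_s\qquad\text{for }\ \omega r_*(x/\omega)\le r\le s,
$$
where $[\,\cdot\,]_r$ is the root mean square over $B_r(x)$.

**(F3) Noncommutative Khintchine inequality** [14]. For a centered Gaussian random operator $X$, and Schatten norms $\|\cdot\|_p$ with $p\ge2$,
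$$
(\mathbb E\|X\|_p^p)^{1/p}\le C\sqrt p\,\max\big\{\|(\mathbb EX^*X)^{1/2}\|_p,\ \|(\mathbb EXX^*)^{1/2}\|_p\big\}.
$$

## III. REGULATED REPRESENTATION OF THE ELASTIC GREEN FUNCTION

Let $M$ be the Fourier multiplier with symbol $m(k)=2e^{-a|k|^2/12}$. Since $m^2\ge4-2a|k|^2/3$, we have $H+M^2\ge4-a\Delta/3$. Hence
$$
G_z=(H+M^2-z)^{-1}
$$
is holomorphic for $|z|<4$. On smaller disks it is bounded from $H^{-1}$ to $H^1$, uniformly in $\omega$ and in the realization.

It is also local. If $\|\nabla f\|_\infty\le\nu$, conjugation by $e^f$ changes $H+M^2:H^1\to H^{-1}$ by $O(\nu)$. For $M^2$ this follows from its Gaussian kernel. For a small fixed $\nu$, therefore,
$$
\|e^fG_ze^{-f}\|_{H^{-1}\to H^1}+\|e^fMe^{-f}\|_{L^2\to L^2\cap L^\infty}\lesssim1. \tag{3}
$$
In the same way, $[x_j,G_z]$ and $[x_j,M]$ are bounded.

The resolvent identity expresses the true Green function $R_z=(H-z)^{-1}$ as
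$$
R_z=G_z+G_zMN_z^{-1}MG_z,\qquad N_z=1-MG_zM, \tag{4}
$$
with $N_z^{-1}=1+MR_zM$. We split
$$
N_z=\bar N_z-V_z,\qquad V_z=M(G_z-\bar G_z)M .
$$
The operator $V_z$ is the disorder that remains at the scale of the wavelength. We first analyze $\bar N_z$.

Write $G_ze^{ik\cdot x}=e^{ik\cdot x}\Psi_z(k)$. The stationary matrix field $\Psi_z(k)$ solves
$$
\big[(\nabla+ik)^*\mathsf C(\nabla+ik)+m(k-i\nabla)^2-z\big]\Psi_z(k)=\mathbb 1 .
$$
For bounded $k$, this operator is coercive in the norm $(\mathbb E|\Psi|^2+\mathbb E|\nabla\Psi|^2)^{1/2}$ and smooth in $(k,z)$, with constants independent of $\omega$. Differentiating the equation shows that all $(k,z)$ derivatives of $\Psi$ are locally bounded in that norm, uniformly in $\omega$.

The mean $\bar G_z$ is the multiplier with symbol $\mathbb E\Psi_z(k)$. By $O(d)$ invariance, this symbol equals $\sum_\alpha h_\alpha(\kappa,z)\Pi_\alpha(k)$, where $\kappa=|k|$. The derivative bounds, (F1) and the Arzelà–Ascoli theorem give
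$$
h_\alpha\to\frac1{c_\alpha^2\kappa^2+m^2-z},\qquad
n_\alpha:=1-m^2h_\alpha\to\frac{c_\alpha^2\kappa^2-z}{c_\alpha^2\kappa^2+m^2-z}. \tag{5}
$$
The convergence is locally uniform, and for $\kappa>0$ it includes all derivatives.

Let $K_\alpha=\{\kappa:\ 1/2\le c_\alpha^2\kappa^2\le5/2\}$. For $\kappa\in K_\alpha$, Rouché's theorem gives exactly one zero $E_\alpha(\kappa)$ of $n_\alpha$ in $|z|\le3$. It is real, because $n_\alpha(\kappa,\bar z)=\overline{n_\alpha(\kappa,z)}$. By the implicit function theorem, $E_\alpha\to c_\alpha^2\kappa^2$ in $C^1(K_\alpha)$. In particular $E_\alpha'\gtrsim1$.

Equation (5) also gives
$$
\frac{m^2h_\alpha}{n_\alpha}=\frac{\beta_\alpha(\kappa,z)}{E_\alpha(\kappa)-z},\qquad
Z_\alpha(\kappa):=(\beta_\alpha h_\alpha)\big|_{z=E_\alpha(\kappa)}\to1, \tag{6}
$$
where $\beta_\alpha$ is holomorphic and tends uniformly to $m^2$. Outside $K_\alpha$ we set $E_\alpha=c_\alpha^2\kappa^2$ and $Z_\alpha=1$. Let $H_{\rm eff}$ and $Z$ be the deterministic multipliers with symbols $\sum_\alpha E_\alpha\Pi_\alpha$ and $\sum_\alpha Z_\alpha\Pi_\alpha$.

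Now let $z=E+iy$ with $1\le E\le2$ and $|y|\le1$. For $\kappa\notin K_\alpha$ we have $|n_\alpha|\gtrsim1$, by Eq. (5) and the decay of $m$. Let $w=w_z$ be the scalar multiplier with symbol
$$
w_z(\kappa)=\Big(1+\sum_\alpha|E_\alpha(\kappa)-z|^{-1}\Big)^{1/2}.
$$
Then
$$
\bar N_z^{-1}=wJw,\qquad \|J\|\le C_J,\qquad 1\le w^2\lesssim1/|y|. \tag{7}
$$

On the set $\mathcal Z=\{1\le E\le2,\ \omega^{4d}\le|y|\le1\}$, this weight has two further properties. First, for $r\ge1$ and $\varphi_r(x)=e^{-\nu|x-x_0|/r}$,
$$
\|\varphi_rw\|^2\prec r. \tag{8}
$$
To see this, let $f$ be supported in a ball of radius $r$. Cover the sphere $|k|=\kappa$ by the caps on which some $|k_j|\ge\kappa/\sqrt d$. On each cap, apply Cauchy–Schwarz in $x_j$ and Plancherel in the other variables. This gives the Agmon–Hörmander trace bound $\int_{|k|=\kappa}|\hat f|^2\lesssim r\|f\|^2$. Since $\int_{K_\alpha}|E_\alpha-z|^{-1}d\kappa\prec1$, it follows that $\|w1_{B_r}\|^2\prec r$. Summing over a covering by balls proves Eq. (8).

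Second, if $f_z\in L^2$ is holomorphic or antiholomorphic on $|z|\le3$, then
$$
\int_1^2\|w_zf_z\|^2\,dE\prec\sup_{|\zeta|=3}\|f_\zeta\|^2. \tag{9}
$$
Indeed, Cauchy's formula gives $|\hat f_z(k)|^2\lesssim\oint|\hat f_\zeta(k)|^2|d\zeta|$, while $\int_1^2w_z(\kappa)^2dE\prec1$ for every $\kappa$.

## IV. NONPERTURBATIVE ANALYSIS

### A. Size of the remaining disorder

An infinite sample contains arbitrarily atypical regions. We therefore introduce the indicator $\theta$ of the ball $|x|\le L$, where $L$ is a large fixed power of $1/\omega$, to be chosen in Sec. IV B. We estimate the fluctuations of
$$
X=P^*G_zP,\qquad P=M\theta w_z\ \ \text{(case 1)},\qquad P=\theta\ \ \text{(case 2)}.
$$
In case 1 we take $z\in\mathcal Z$, and in case 2 we take $|z|=3$.

Put $T_+=\nabla G_zP$ and $T_-=\nabla G_{\bar z}P$, and define
$$
\mathcal E(r)=\sup_{x,\pm}\|1_{B_r(x)}T_\pm\|^2,\qquad r_+=\sup_{|x|\le2L}r_*(x/\omega).
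$$
The Appendix shows that, for $r\ge\omega$,
$$
\mathcal E(r)\prec r_+^d\times\begin{cases}\min(r^d,\ r,\ 1/|y|),&\text{case 1},\\ \min(r^2,\ 1),&\text{case 2}.\end{cases} \tag{10}
$$
Let $p$ be a large fixed multiple of $|\ln\omega|$. By (F2) and a union bound, $(\mathbb E\,r_+^{dp})^{1/p}\prec1$.

We linearize $X$ by the Maurey–Pisier argument [15]. Let $\eta'$ be an independent copy of $\eta$. The derivative of $X$ in the direction $\eta'$ is
$$
X'(\eta,\eta')=-T_-^*\,\eta'_\omega\,\mathsf C'(\eta_\omega)\,T_+ .
$$
It is well defined because $\eta'$ grows at most logarithmically, while $T_\pm$ decay exponentially at infinity by Eq. (3).

With $\eta^s=\eta\sin s+\eta'\cos s$, we have
$$
X(\eta)-X(\eta')=\int_0^{\pi/2}X'(\eta^s,\partial_s\eta^s)\,ds .
$$
Each pair $(\eta^s,\partial_s\eta^s)$ has the law of $(\eta,\eta')$. Jensen's inequality therefore gives
$$
\mathbb E\|X-\bar X\|_p^p\le(\pi/2)^p\,\mathbb E\|X'\|_p^p. \tag{11}
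$$

For fixed $\eta$, the operator $X'$ is Gaussian. Let $\mathbb E'$ denote the average over $\eta'$. For $T=T_\pm$ and a matrix field $f\in L^2$,
$$
\mathbb E'\|T^*\eta'_\omega f\|^2=(2\pi)^{-d}\int S_\omega(q)\,\|T^*e^{iq\cdot x}f\|^2dq. \tag{12}
$$
This expression is monotone in $S_\omega$. By Eq. (1),
$$
S_\omega(q)\lesssim\sum_{r=2^j\omega,\ j\ge0}(\omega/r)^\gamma\,r^de^{-r^2|q|^2},
$$
as one sees by keeping the term with $r\approx\max(\omega,1/|q|)$.

The density $r^de^{-r^2|q|^2}$ corresponds to a covariance proportional to $r^{-d}\int j_s(x)j_s(x')\,ds$, where $j_s(x)=e^{-|x-s|^2/2r^2}$. Its contribution to Eq. (12) is thus a constant times
$$
r^{-d}\!\int\|T^*j_sf\|^2ds\le\sup_s\|j_s^{1/2}T\|^2\;r^{-d}\!\int\|j_s^{1/2}f\|^2ds\lesssim\mathcal E(r)\|f\|^2 .
$$
Since $\mathsf C'$ is bounded, we obtain
$$
\mathbb E'X'^*X'\lesssim\sigma^2\,T_+^*T_+,\qquad \mathbb E'X'X'^*\lesssim\sigma^2\,T_-^*T_-,\qquad
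\sigma^2=\sum_{r=2^j\omega}(\omega/r)^\gamma\mathcal E(r).
$$
Summing Eq. (10) gives
$$
\sigma^2\prec r_+^d\,\omega^\gamma\big(1+|y|^{\gamma-1}\big)\quad\text{(case 1)},\qquad \sigma^2\prec r_+^d\,\epsilon^2\quad\text{(case 2)}.
$$

The Kato–Seiler–Simon inequality gives $\|(1-\Delta)^{-1/2}\theta\|_p\lesssim L^{d/p}\lesssim1$. Hence $\|T_\pm\|_p\lesssim|y|^{-1/2}$ in case 1, and $\|T_\pm\|_p\lesssim1$ in case 2. Applying (F3) for fixed $\eta$, and then Eq. (11), we find that $(\mathbb E\|X-\bar X\|^p)^{1/p}$ is $\prec\delta(1/|y|)$ in case 1 and $\prec\epsilon$ in case 2.

By Markov's inequality, these bounds are exceeded by a factor $e$ with probability at most $e^{-p}$, an arbitrarily high power of $\omega$. Moreover, $X$ is Lipschitz in $z$ with a constant polynomial in $1/\omega$, so a net of polynomial size controls all $z$. We conclude that there are a constant $C_1$ and an event $\mathcal G$, of probability at least $1-\omega^A$, on which
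$$
\|w\theta V_z\theta w\|\le b(y):=|\ln\omega|^{C_1}\delta(1/|y|)\qquad(z\in\mathcal Z), \tag{13}
$$
$$
\|\theta(G_z-\bar G_z)\theta\|\prec\epsilon\qquad(|z|=3). \tag{14}
$$
Equation (13) supplies a small parameter at any contrast.

### B. Propagation up to the mean free path

We first dispose of the cutoff. For $z\in\mathcal Z$, the operators $G$, $\bar G$, $M$, $\theta$, $N^{-1}$ and $\bar N^{-1}$, and their commutators with $x_j$, have norms $\lesssim|y|^{-2}\le\omega^{-8d}$. A product $O$ of boundedly many of them therefore satisfies
$$
\|(1-\theta)O\chi\|\le L^{-1}\big\||x|O\chi\big\|\lesssim L^{-1}\omega^{-A-C},
$$
with $C$ independent of $L$. We choose $L$ so large that inserting or deleting $\theta$ in the products below causes errors $O(\omega^A)$. These errors are not displayed.

Work on $\mathcal G$. Take $u=\chi u_0$ with $\|u_0\|\le1$, and any $v$ with $\|v\|\le1$. Put
$$
f=wMG_zu,\qquad f'=wMG_z^*v,\qquad F=w^{-1}N_z^{-1}MG_zu .
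$$
Equations (4) and (7), with the identity $N^{-1}=\bar N^{-1}+\bar N^{-1}VN^{-1}$, give
$$
(v,(R_z-G_z)u)=(f',F),\qquad F=Jf+J(w\theta V\theta w)F. \tag{15}
$$
Let
$$
Q_z=R_z-G_z-G_zM\big(\bar N^{-1}+\bar N^{-1}V\bar N^{-1}\big)MG_z .
$$
If $C_Jb\le1/2$, then $\|F\|\lesssim\|f\|$, and one iteration of Eq. (15) gives $|(v,Q_zu)|\lesssim b^2\|f\|\|f'\|$. By Eq. (9),
$$
\int_1^2|(v,Q_zu)|\,dE\prec b(y)^2. \tag{16}
$$
This bound also holds when $C_Jb>1/2$. In that case the spectral theorem gives $\int|(v,R_zu)|dE\prec1$, and Eqs. (9) and (13) show that the other terms of $Q_z$ contribute $\prec1+b\lesssim b^2$.

Next we replace the two outer factors $G_z$ in the last term of $Q_z$ by $\bar G_z$. We insert $\theta$ on both sides of each difference $G_z-\bar G_z$, and use Eqs. (9), (13) and (14). The replacement costs $\prec\epsilon(1+b)$ in Eq. (16).

To pass to the time domain we use the Helffer–Sjöstrand formula. For $1\le t\le\tau$, set
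$$
\tilde g(z)=\phi(ty)\sum_{j=0}^2g^{(j)}(E)\frac{(iy)^j}{j!},\qquad
\mathcal H[\Phi]=\frac1\pi\int\partial_{\bar z}\tilde g\ \Phi(z)\,dE\,dy,
$$
where $\phi\in C_c^\infty(-1,1)$ equals 1 near zero. Then
$$
|\partial_{\bar z}\tilde g|\lesssim t^3y^2\,1_{|y|\le1/t}.
$$
For holomorphic $\Phi$ and real $E'$, we have $\mathcal H[\Phi]=0$ and $\mathcal H[\Phi/(E'-z)]=g(E')\Phi(E')$. With Eq. (6), it follows that
$$
\mathcal H[R]=U(t),\qquad\mathcal H[G]=0,\qquad\mathcal H[\bar GM\bar N^{-1}M\bar G]=Z\,g(H_{\rm eff}).
$$
The term of first order in $V$ is
$$
Y=\mathcal H\big[\Xi_z(G_z-\bar G_z)\Xi_z\big],\qquad\Xi_z=M^2\bar G_z\bar N_z^{-1}.
$$
It satisfies $\mathbb EY=0$, and $\|Y\|\lesssim t^2$ in every realization.

Since $\delta(t)/t$ is decreasing, $b(y)\prec\delta(t)/(t|y|)$ for $|y|\le1/t$. We integrate the preceding bounds against $t^3y^2dy$. In the omitted strip $|y|<\omega^{4d}$ every operator is $O(y^{-2})$, so the strip contributes $\lesssim t^3\omega^{4d}\le\omega^d$. The result is
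$$
\big\|[U(t)-Zg(H_{\rm eff})-Y]\chi\big\|\prec\delta(t)^2+\epsilon,\qquad\|Y\chi\|\prec\delta(t). \tag{17}
$$
Because $\epsilon\le\delta(t)+\omega$, we have proved the following.

**Theorem 1.** *With probability at least $1-\omega^A$, for all $1\le t\le\tau$,*
$$
\Big\|\Big[\vartheta(H)e^{-it\sqrt H}-Z\,\vartheta(H_{\rm eff})e^{-it\sqrt{H_{\rm eff}}}\Big]\chi\Big\|\prec\delta(t)+\omega .
$$
*The multipliers $Z$ and $H_{\rm eff}$ are deterministic and independent of $t$. As $\omega\to0$, $\|Z-1\|\to0$, and the group velocities of $H_{\rm eff}$ in the band tend to $c_\parallel$ and $c_\perp$.*

### C. Spatial extent of the modes

Take $y=|\ln\omega|^{2C_1+1}/\tau$, so that $C_Jb(y)\le1/2$. Let $u$ and $v$ be unit vectors supported in a ball $B\subset\{|x|\le\omega^{-A}\}$ of radius $r\ge1$. Equations (3) and (8) give $\|f\|^2,\|f'\|^2\prec r$. Equation (15) then yields $\|1_BR_z1_B\|\prec r$.

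The spectral theorem gives $1_{[E-y,E+y]}(H)\le2y\operatorname{Im}R_{E+iy}$. Hence $\|1_B1_{[E-y,E+y]}(H)\|^2\prec r/\tau$, which proves the next statement.

**Theorem 2.** *With probability at least $1-\omega^A$, the bound*
$$
\int_B|\psi|^2\prec\frac r\tau\,\|\psi\|^2
$$
*holds simultaneously for all $E\in[1,2]$, all $\psi$ in the spectral subspace of $H$ for $[E-1/\tau,E+1/\tau]$, and all balls $B\subset\{|x|\le\omega^{-A}\}$ of radius $r\ge1$.*

In particular, any such ball that holds half the weight of an eigenmode has physical radius at least $\ell/|\ln\omega|^C$.

### D. Lower bound on the scattering

We now assume that $\lambda'\ge0$ and $\mu'>0$. This includes the case $\lambda=\mu$ of Ref. [3], with the moduli made positive and bounded by a function with positive derivative. Let $u$ be a deterministic wave packet of one polarization $\alpha$, with
$$
\|u\|=1,\qquad\||x|u\|\le\omega^{-A},\qquad\operatorname{supp}\hat u\subset\{1.4\le c_\alpha^2|k|^2\le1.6\}. \tag{18}
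$$

We bound $\mathbb E\|Yu\|^2$ from below by projecting orthogonally onto the linear functionals of $\eta$. By Gaussian integration by parts, the projection of $G_z$ is
$$
\int\eta_\omega(x)\,\mathbb E\big[\delta G_z/\delta\eta_\omega(x)\big]\,dx .
$$
Its Fourier kernel is $-(2\pi)^{-d/2}\hat\eta_\omega(k-k')\Gamma_z(k,k')$, with the dressed vertex
$$
\Gamma_z(k,k')=\mathbb E\Big[\big((\nabla+ik)\Psi_{\bar z}(k)\big)^*\,\mathsf C'(\eta_\omega)\,(\nabla+ik')\Psi_z(k')\Big].
$$
By Sec. III, $\Gamma$ is holomorphic in $z$ and has locally bounded derivatives, uniformly in $\omega$.

We keep only outgoing waves with the same polarization, in the region
$$
\mathcal D=\big\{|k-k'|\le c,\ \ \big||k|-|k'|\big|\le c/t\big\},
$$
where $c$ is a small constant. Put $E=E_\alpha(|k|)$, $E'=E_\alpha(|k'|)$ and
$$
\Phi(z)=\beta_\alpha(|k|,z)\,\beta_\alpha(|k'|,z)\,\Pi_\alpha(k)\Gamma_z(k,k').
$$
Equation (6) and partial fractions give
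$$
\mathbb E\|Yu\|^2\gtrsim\iint_{\mathcal D}S_\omega(k-k')\left|\frac{g(E)\Phi(E)-g(E')\Phi(E')}{E-E'}\,\hat u(k')\right|^2dk\,dk'. \tag{19}
$$

The forward vertex is bounded away from zero. To see this, let $\mathbf e$ be a unit vector in the range of $\Pi_\alpha(k')$, and let $s$ be the symmetric part of $(\nabla+ik')\Psi_{E'}(k')\mathbf e$. Then
$$
\mathbb E|s|^2\lesssim1,\qquad|\mathbb Es|\ge h_\alpha|k'|/\sqrt2\gtrsim1 .
$$
For a large constant $n$, Cauchy–Schwarz gives $\mathbb E[|s|1_{|\eta_\omega|\le n}]\gtrsim1$. Since $\mu'$ has a positive minimum on $[-n,n]$,
$$
(\mathbf e,\Gamma_{E'}(k',k')\mathbf e)\ge2\,\mathbb E\big[\mu'(\eta_\omega)|s|^2\big]\gtrsim1 .
$$
By uniform continuity, $|\Phi(E')\mathbf e|\gtrsim1$ throughout $\mathcal D$ when $c$ is small.

On $\mathcal D$ we also have $\vartheta(E)=\vartheta(E')=1$ and $t|E-E'|\le1$. Hence $|g(E)-g(E')|\gtrsim t|E-E'|$. The quotient in Eq. (19) equals
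$$
\frac{g(E)-g(E')}{E-E'}\,\Phi(E')+O(1),
$$
so its action on $\hat u(k')$ has size $\gtrsim t|\hat u(k')|$ once $t$ exceeds a constant $t_0$.

For fixed $k'$, the allowed values of $k$ fill a volume $\gtrsim1/t$ and include the ball of radius $c/t$ about $k'$. Since $S_\omega(q)\gtrsim\omega^\gamma|q|^{-2\rho}$ for $|q|\le1$,
$$
\mathbb E\|Yu\|^2\gtrsim t^2\omega^\gamma\big(t^{-1}+t^{-\gamma}\big)=\delta(t)^2\qquad(t\ge t_0). \tag{20}
$$

Finally, Eq. (17) gives
$$
\Big|I(t)^{1/2}-\big(\mathbb E\|Yu\|^2\big)^{1/2}\Big|\prec\delta(t)^2+\epsilon,\qquad \mathbb E\|Yu\|^2\prec\delta(t)^2+\epsilon^2 .
$$
The complement of $\mathcal G$ is harmless here, since it contributes $\lesssim t^2\omega^{A/2}\le\omega$ to the root mean squares. The condition $\delta(t)\gg\epsilon$ forces $t\ge t_0$. Combining these bounds with Eq. (20) proves the last result.

**Theorem 3.** *Suppose that $\lambda'\ge0$, $\mu'>0$, and $u$ satisfies Eq. (18). There is a constant $C$ such that*
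$$
C^{-1}\delta(t)^2\le I(t)\le|\ln\omega|^C\delta(t)^2
$$
*for all $t\ge1$ with $|\ln\omega|^C\epsilon\le\delta(t)\le|\ln\omega|^{-C}$.*

### E. The scattering regimes

By Theorems 1 and 3, $I(t)$ is smaller than a positive power of $\omega$ for $t\le\omega^c\tau$, for any $c>0$. It reaches an inverse power of $|\ln\omega|$ at a time within a logarithmic factor of $\tau$. In this sense $\ell=\tau/\omega$ is the mean free path.

After a physical travel time $T=t/\omega$ in the range of Theorem 3, the scattered intensity is, up to logarithms,
$$
I\approx\omega^{1+\gamma}T+\omega^2T^{2-\gamma}.
$$
There are three regimes.

(i) For $\rho=0$, $I\approx\omega^{d+1}T$ and $\ell=\omega^{-(d+1)}$. Rayleigh's exponent therefore holds at every contrast.

(ii) For $0<\rho\le(d-1)/2$, the loss is still linear in $T$, and $\ell=\omega^{-(d+1-2\rho)}$.

(iii) For $(d-1)/2<\rho<d/2$, momentum transfers of order $1/t$ dominate Eq. (20). The loss grows faster than linearly, and $\ell=\omega^{-2/(2+2\rho-d)}$. As $\rho\to d/2$, the exponent approaches that of the wavelength. The analogous random-phase effect is known for weakly random Schrödinger and paraxial equations [16].

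## V. COMPARISON WITH THE RG FLOW AND WITH ACOUSTIC WAVES

At $|y|=1$, Eq. (13) gives $\|\theta V_z\theta\|^2\prec\omega^{d-2\rho}$. In 2D this is $\omega^2$ for short-range disorder and $\omega^{2-2\rho}$ for correlated disorder. These are the rates given by the linear terms of the $\beta$ functions of Ref. [3], but here they hold for all values of $D_0$ and $D_\rho$.

For bounded positive moduli, therefore, the one-loop separatrix does not mark a change in the low-frequency scaling. Nor do the values $\rho\simeq0.14$ and $0.18$, at which the one-loop flow changes its structure. Qualitative irrelevance of the disorder already follows from (F1). Theorems 1 and 3 determine how far a wave travels before the disorder matters again, and show that in 2D the scattering law changes at $\rho=1/2$.

The proofs also apply, with a single polarization, to the acoustic operator $-\nabla\cdot\mu(\eta)\nabla$. The table compares the distances over which a deterministic description is established, with logarithms omitted. The middle column follows from the error bounds of Ref. [4], which also cover strongly elliptic systems.

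| Medium | Ref. [4] | Theorem 1 |
|---|---|---|
| $d=2$, $\rho=0$ | $\omega^{-2}$ | $\omega^{-3}$ |
| $d=3$, $\rho=0$ | $\omega^{-2}$ | $\omega^{-4}$ |
| $d\ge4$, $\rho=0$ | $\omega^{-(\lfloor d/2\rfloor+1)}$ | $\omega^{-(d+1)}$ |
| $d=2$, $0<\rho\le1/2$ | $\omega^{-2/(1+\rho)}$ | $\omega^{-(3-2\rho)}$ |
| $d=2$, $1/2<\rho<1$ | $\omega^{-2/(1+\rho)}$ | $\omega^{-1/\rho}$ |

The gain arises because two-scale error bounds grow at least linearly in time, whereas $\delta(t)$ grows as $\sqrt t$ for $\gamma\ge1$. Reference [4] remains more precise at shorter times, and it does not require isotropy.

## VI. SUMMARY

We determined the low-frequency mean free path of elastic waves, up to logarithms, for every $d\ge2$, every $0\le\rho<d/2$, and any finite contrast. The same length bounds the extent of localized modes from below. In this class of media, the results remove the one-loop, weak-disorder and 2D restrictions of the earlier RG analysis.

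The range $\rho\ge d/2$ is not covered, since Eq. (1) then defines no stationary field. Our estimates also stop at the mean free path, so they do not decide whether modes of a fixed frequency localize on much larger scales, as scaling theory predicts in 2D [1]. Recent preprints announce pure point spectrum in 2D, and absolutely continuous spectrum at weak disorder for $d\ge3$, for the lattice Anderson model with independent uniform potentials [17]. Those statements do not include the elastic operator considered here.

## Appendix: Local Energy Bounds

We prove Eq. (10). For $r\ge1$, case 2 follows from $\|T_\pm\|\lesssim1$. In case 1, Eq. (3) gives $\|1_{B_r(x_0)}T_\pm\|\lesssim\|\varphi_r\theta w\|$, and Eqs. (7) and (8) give the claim.

For $r\le1$ and $|x_0|>2L$, Eq. (3) bounds the norm by $Ce^{-\nu L}\|w\|$ in case 1 and by $Ce^{-\nu L}$ in case 2, which suffices. It remains to treat $\omega\le r\le1$ and $|x_0|\le2L$.

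Suppose that $(H-z)u=f$ in $B_1(x_0)$, with $|z|\le3$. We claim that, for dyadic $r\in[\omega r_+,1]$,
$$
[\nabla u]_r\lesssim\|u\|_{H^1(B_1)}+\sum_{r\le s\le1}s\,[f]_s, \tag{A1}
$$
where $s$ runs over dyadic radii.

Let $s_0$ be a small dyadic constant. The claim is trivial for $r>s_0$. For $r\le s\le s_0$, solve $Hv_s=f+zu$ with $v_s\in H_0^1(B_s)$. The Korn and Poincaré inequalities give $[\nabla v_s]_s\lesssim s[f+zu]_s$. On $B_r$,
$$
u=(u-v_{s_0})+\sum_{r\le s<s_0}(v_{2s}-v_s)+v_r .
$$
The first term is annihilated by $H$ in $B_{s_0}$, and each $v_{2s}-v_s$ is annihilated by $H$ in $B_s$. We apply (F2) to these terms, and repeat the argument for every dyadic radius between $r$ and $s_0$. For $\Lambda=\max_{r\le s\le s_0}[\nabla u]_s$, this gives
$$
\Lambda\lesssim[\nabla u]_{s_0}+\sum_{r\le s\le s_0}s\big([f]_s+[u]_s\big).
$$
The Poincaré inequality on successive balls gives $[u]_s\lesssim[u]_{s_0}+s_0\Lambda$. For small $s_0$, the resulting term $s_0^2\Lambda$ is absorbed on the left. This proves Eq. (A1).

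Now let $\|v\|=1$.

In case 1, take $u=G_zMh$ with $h=\theta wv$, so that $f=M(h-Mu)$. By Eqs. (3) and (8),
$$
\|u\|_{H^1(B_1)}+\|f\|_{L^\infty(B_1)}\lesssim\|\varphi_1h\|\prec1 .
$$
Equation (A1) gives $\int_{B_r}|\nabla u|^2\prec r^d$.

In case 2, take $u=G_z\theta v$, so that $f=\theta v-M^2u$ and $\|u\|_{H^1}+\|f\|\lesssim1$. Then $[f]_s\lesssim s^{-d/2}$, and Eq. (A1) gives $\int_{B_r}|\nabla u|^2\prec r^2$.

For a general $r\ge\omega$, we enlarge the ball to the first dyadic radius above $r_+r$, which costs a factor $\lesssim r_+^d$. If that radius exceeds 1, the bound on $\|u\|_{H^1(B_1)}$ already suffices. The same argument applies with $\bar z$ in place of $z$, and Eq. (10) follows.
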